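\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amscd}
\usepackage{hyperref}

\title[Terminal singularities with unbounded index]
{Terminal singularities with unbounded index in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{nothing}[thm]{}
\numberwithin{equation}{section}

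\begin{document}

\begin{abstract}
We show that, in any positive characteristic, the index of a terminal
singularity is not bounded in terms of its dimension and its minimal log
discrepancy. Indeed, in characteristic $p$, every rational number between
$2p+3$ and $n-2p-2$ is the minimal log discrepancy of $n$-dimensional
$\Q$-factorial terminal singularities of arbitrarily large index.
We also construct plt pairs which violate precise inversion of adjunction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Minimal log discrepancies are at the centre of Shokurov's approach to the
termination of flips \cite{Sho04}. One of his conjectures, the
\emph{index conjecture}, predicts that the Cartier index of $K_X$ at a point
$P\in X$ is bounded in terms of $\dim X$ and $\mld_P(X)$
\cite[Question 5.2]{Kaw15}. In characteristic zero, it is known for surfaces
\cite{CH21}, canonical threefolds \cite{Kaw15}, toric singularities
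\cite{Amb09} and quotient singularities \cite{NS22}. Recently, Nakamura and
Shibata found three dimensional log canonical counterexamples \cite{NS26b}.
These are not klt, and they propose the klt case as a revised form of the
conjecture.

Our first result is that the revised conjecture fails in every positive
characteristic. It fails already for terminal singularities, and for all the
rational values in a long interval.

\begin{thm}\label{intro-index}
Let $k$ be an algebraically closed field of characteristic $p>0$.
Let $n$ be an integer and let $\alpha$ be a rational number such that
\[
2p+3\leq \alpha\leq n-2p-2.
\]
Then, for any positive integer $d$, there exist an $n$-dimensional
$\Q$-factorial terminal variety $X$ over $k$ and a closed point $P\in X$
such that
\begin{enumerate}
\item $\mld_P(X)=\alpha$, and
\item the Cartier index of $K_X$ at $P$ is divisible by $d$.
\end{enumerate}
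\end{thm}

Thus, there are counterexamples in each dimension $n\geq 4p+5$. Moreover, the
minimal log discrepancies of $n$-dimensional terminal singularities are dense
in an interval of length $n-4p-5$. This is in contrast with Shokurov's
prediction that they satisfy the ascending chain condition.

A second conjecture, \emph{precise inversion of adjunction}
\cite[Chapter 17]{Kol92}, predicts that $\mld_P(Y,D)=\mld_P(D)$ if $D$ is a
normal Cartier divisor on $Y$. In characteristic zero, it holds for local
complete intersections \cite{EM04} and it fails for some pairs which are not
plt \cite{NS24}, whilst the preprints \cite{Lan26,LSC26} together assert it
for dlt pairs. Our construction shows that the plt case fails in positive
characteristic:

\begin{thm}\label{intro-pia}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let
$n\geq 4p+5$ be an integer. Then there exist an $n$-dimensional variety $Y$
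over $k$, a Cartier prime divisor $D$ on $Y$ and a closed point $P\in D$
such that
\begin{enumerate}
\item $Y$ and $D$ are normal, $\Q$-factorial and terminal,
\item $(Y,D)$ is plt, and
\item $\mld_P(Y,D)\leq \frac np+2p-2<n-2p\leq \mld_P(D)$.
\end{enumerate}
\end{thm}

The dimension of our examples grows with $p$, and we obtain no information
about these conjectures in characteristic zero.

\subsection{Sketch of the proof}\label{ss-sketch}
Let us explain where the examples in Theorem~\ref{intro-index} come from.
The terminal singularity $Z=\frac1m(1,-1,1)$, with coordinates $z_1,z_2,z_3$,
has index $m$. For $0<q<m$, there is a divisor over $Z$ with log discrepancy
$1+q/m$, along which $z_3^m$ vanishes to order $q$. In order to keep the
minimal log discrepancy fixed as $m$ grows, we want to get rid of the divisors
with $q\leq N$, for a prescribed $N$.

Call a divisorial valuation $v$ on a quotient by $\mu_p$ \emph{twisted} if it
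takes a non-integral value on some semi-invariant function. Suppose that we
are given a cone $V$ with an action of $\mu_p$, and invariant functions
$x_\infty,x_0$ of degree one, such that
\begin{enumerate}
\item the pair $(V,\ddiv(x_\infty x_0))$ is log canonical, and the grading has
log discrepancy zero, and
\item the equations of $V$ force $v(x_0)>v(x_\infty)$ whenever $v$ is twisted.
\end{enumerate}
Let $\mu_p$ act with weight one on the coordinates $t_1,\dots,t_c$ of $\A^c$,
and consider
\[
X=\{x_\infty=t_1^{pN},\ x_0=z_3^m\}/\mu_p\ \subset\
(V\times\A^c\times Z)/\mu_p .
\]
Thanks to (1), the singularities of $X$ stay mild however large $N$ and $m$
are. The coordinates $t_l$ contribute at least $c$ to the log discrepancy of an
untwisted valuation, but they may contribute only $c/p$ to that of a twisted
one. Hence, for large $c$, the minimal log discrepancy is computed by a twisted
valuation. By (2), such a valuation satisfies $v(z_3^m)>N$, as we wanted.

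The idea of raising the minimal log discrepancy of a quotient through the
absence of some twisted valuations is due to Nakamura and Shibata, who use
virtually free actions on non-klt singularities \cite{NS24,NS26a,NS26b}.
Here the cone is terminal, and the missing valuations are cut out by an
inequality which we are free to move.

\subsubsection{Construction}
It remains to find $V$. Consider the form
\[
\Phi(x)=a_\infty x_\infty^p+a_0x_0^p+\dots+a_{p-1}x_{p-1}^p,
\]
where the coefficients are parameters close to $(0,1,\dots,1)$ and $x_l$ has
weight $l$ for $0\leq l\leq p-1$. A twisted valuation takes distinct values on
the last $p$ terms, and so the hypersurface $\{\Phi=0\}$ satisfies (2).
However, the log discrepancy in (1) is $-1$. We recover the missing unit by
adding a second vector $y$, taken modulo $x$, such that $\Phi(y)=1$. This
condition makes sense because $\Phi$ is additive. For $p=2$, the result is a
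cone over a family of del Pezzo surfaces of index two with $K^2=16$. Regular
del Pezzo surfaces over imperfect fields with these invariants were constructed
by Tanaka \cite[Example 5.4]{Tan26} (see also \cite{Mad16}).

We do not construct a resolution of $X$. Instead, we estimate all the log
discrepancies by writing a generator of the canonical sheaf in terms of
logarithmic forms. The formula we need is proved in Section~\ref{s-quotient}.
The varieties $V$ and $X$ are studied in Section~\ref{s-cone}, and the two
theorems are deduced in Section~\ref{s-examples}.

\section{Preliminaries}

\subsection{Notation}
We fix an algebraically closed field $k$ of characteristic $p>0$. All varieties
and all differentials are over $k$. Our conventions on singularities are those
of \cite{Kol13}.

Let $X$ be a normal variety and let $\Delta$ be a $\Q$-divisor such that
$K_X+\Delta$ is $\Q$-Cartier. A \emph{divisor over} $X$ is a prime divisor $E$
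on a normal variety with a birational morphism to $X$. We write $a(E,X,\Delta)$
for its log discrepancy, and we call $\ord_E$ a \emph{divisorial valuation}.
Given a closed point $P\in X$, the \emph{minimal log discrepancy}
$\mld_P(X,\Delta)$ is the infimum of $a(E,X,\Delta)$ over all $E$ with centre
$P$. We omit $\Delta$ if it is zero. We say that $X$ is \emph{terminal}
(resp.\ $(X,\Delta)$ is \emph{plt}) if $a(E,X)>1$ (resp.\ $a(E,X,\Delta)>0$)
for every exceptional divisor $E$ over $X$.

\subsection{Logarithmic forms}\label{ss-log}
Let $K$ be the function field of an $n$-dimensional normal variety $X$.
Given $v=\ord_E$ and a non-zero $\sigma\in(\Omega_K^n)^{\otimes q}$, we denote
by $v(\sigma)$ the order of vanishing of $\sigma$ along $E$. If $v(\sigma)=0$
whenever $E$ is a prime divisor on $X$, then $qK_X\sim0$ and
\begin{equation}\label{e-discrep}
a(E,X)=1+\frac{v(\sigma)}{q}
\end{equation}
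for every divisor $E$ over $X$.

For a sequence $u=(u_1,\dots,u_s)$ of non-zero rational functions, we set
\[
\dlog u:=\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_s}{u_s}.
\]
We use two standard facts, in which $s=n$ and $\dlog u\neq0$.
\begin{enumerate}
\item[(a)] $v(\dlog u)\geq-1$ for any divisorial valuation $v$. This is seen by
writing each $u_l$ as a unit times a power of a uniformiser.
\item[(b)] Assume that $K$ is the function field of a torus and that $u$ is a
basis of its character lattice $M$. Then the monomial valuation $v$ defined by
a surjection $M\to\Z$ is the valuation of a toric divisor, and
$v(\dlog u)=-1$.
\end{enumerate}

\section{Log discrepancies on quotients by
\texorpdfstring{$\mu_p$}{mu p}}\label{s-quotient}

An action of $\mu_p$ on an affine variety is the same as a $\Z/p\Z$-grading of
its coordinate ring. We call the degree $\wt(u)\in\Z/p\Z$ of a homogeneous
element $u$ its \emph{weight}. Since the quotient map is inseparable, we cannot
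compare top forms by pulling them back. In this section, we provide a
substitute (Lemma~\ref{l-theta}) and we deduce a formula for log discrepancies
(Proposition~\ref{p-formula}).

\subsection{Graded function fields}
Let $L=\bigoplus_{i\in\Z/p\Z}L_i$ be a graded $k$-algebra which is the function
field of an $n$-dimensional variety. Assume that $L_1\neq0$ and let $K:=L_0$.
Note that $L^p\subset K$. Each valuation $v$ of $K$ extends uniquely to $L$, by
the rule $v(g)=v(g^p)/p$.

\begin{lem}\label{l-theta}
There is an $L$-linear isomorphism
$\theta\colon\Omega_L^n\to\Omega_K^n\otimes_KL$ such that
\[
\theta(\dlog u\wedge\eta)=\dlog(u^p)\wedge\eta
\]
for any homogeneous $u\in L^\times$ and any $\eta\in\Omega_K^{n-1}$, where
$\dlog(u^p)$ is taken in $\Omega_K^1$.
\end{lem}

\begin{proof}
Pick a non-zero $t\in L_1$ and let $f:=t^p$. Then $L=K[t]/(t^p-f)$ and
$f\notin K^p$. Hence $\Omega_K^1$ has a basis of the form
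$df,dg_2,\dots,dg_n$. The image of $df$ in $\Omega^1_L$ is zero, and
$dt,dg_2,\dots,dg_n$ is a basis of $\Omega_L^1$. We define $\theta$ by
\[
\theta(\dlog t\wedge dg_2\wedge\dots\wedge dg_n)
:=\dlog f\wedge dg_2\wedge\dots\wedge dg_n.
\]
The required equality holds for $u=t$, as both sides vanish if $\eta$ is
divisible by $df$. In general, $u=t^ig$ for some $g\in K^\times$. The map
$\Omega_K^n\to\Omega_L^n$ is zero, so that
$\dlog u\wedge\eta=i\dlog t\wedge\eta$ in $\Omega^n_L$. On the other hand,
$\dlog(u^p)=i\dlog f$ in $\Omega_K^1$. Thus, the equality holds for $u$.
\end{proof}

\begin{dfn}
Let $v$ be a divisorial valuation of $K$ and let $\omega\in\Omega_L^n$ be
non-zero. Write $\theta(\omega)=g\eta$ with $g\in L$ and $\eta\in\Omega_K^n$.
We define
\[
A(v,\omega):=1+v(g)+v(\eta).
\]
\end{dfn}

\begin{lem}\label{l-log}
Let $\omega=g\dlog u$ be non-zero, where $g\in L$ and $u=(u_1,\dots,u_n)$
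consists of homogeneous elements of $L^\times$.
\begin{enumerate}
\item We have $A(v,\omega)\geq v(g)$ for any divisorial valuation $v$ of $K$.
\item Assume that $L=k(u_1,\dots,u_n)$. Let $\nu_1,\dots,\nu_n$ be rational
numbers such that $\nu_l\equiv\wt(u_l)/p \bmod\Z$ for all $l$ and $\nu_l=1$ for
some $l$. Let $v$ be the monomial valuation with $v(u_l)=\nu_l$. Then $v|_K$ is
a divisorial valuation and $A(v,\omega)=v(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the homomorphism $\Z^n\to\Z/p\Z$ given by the weights of the $u_l$.
There is a basis of $\Z^n$ whose last $n-1$ members lie in its kernel. Let
$w_1,\dots,w_n$ be the corresponding Laurent monomials in $u$. Then
$\dlog u=\pm\dlog w$ and $w_2,\dots,w_n\in K$. By Lemma~\ref{l-theta},
\[
\theta(\omega)=\pm g\dlog(w_1^p,w_2,\dots,w_n).
\]
Hence (1) follows from (a) of Subsection~\ref{ss-log}.

In the situation of (2), the field $k(w_1^p,w_2,\dots,w_n)$ is contained in $K$
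and $L$ has degree $p$ over it. Therefore, it equals $K$. The lattice generated
by $w_1^p,w_2,\dots,w_n$ consists of the monomials of weight zero, and $v$ maps
it onto $\Z$ by our assumptions. Hence (2) follows from (b) of
Subsection~\ref{ss-log}.
\end{proof}

\subsection{A discrepancy formula}

\begin{prop}\label{p-formula}
Let $\widetilde X=\Spec R$ be an $n$-dimensional normal affine variety, where
$R$ is $\Z/p\Z$-graded. Let $X:=\Spec R_0$, and let $K\subset L$ be the
function fields of $X$ and $\widetilde X$. Assume that
\begin{enumerate}
\item[(a)] the common zero locus of $R_1$ has codimension at least two, and
\item[(b)] $m\ddiv(\omega)+\ddiv(h)=0$ on $\widetilde X$, for some non-zero
$\omega\in\Omega_L^n$, some $h\in K^\times$ and some positive integer $m$.
\end{enumerate}
Then $\widetilde X\to X$ is a finite homeomorphism, $X$ is normal,
$pmK_X\sim0$, and
\[
a(E,X)=A(v,\omega)+\frac{v(h)}m
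\]
for any divisor $E$ over $X$, where $v=\ord_E$.
\end{prop}

\begin{proof}
The first two assertions follow from $R^p\subset R_0=R\cap K$. The field
$L=R\otimes_{R_0}K$ is graded, with $L_0=K$ and $L_1\neq0$. Write
$\theta(\omega)=g\eta$ as above and let
\[
\sigma:=g^{pm}h^p\,\eta^{\otimes pm}\in(\Omega_K^n)^{\otimes pm}.
\]
By \eqref{e-discrep}, it suffices to show that $v(\sigma)=0$ if $E$ is a prime
divisor on $X$.

Let $\MO\subset\widetilde\MO$ be the local rings of $X$ and $\widetilde X$ at
the generic point of $E$. They are regular, so that $\Omega^1_{\MO}$ and
$\Omega^1_{\widetilde\MO}$ are free of rank $n$. By (a), some $t\in R_1$ is a
unit in $\widetilde\MO$. Thus, $\widetilde\MO=\MO[t]/(t^p-f)$ for a unit
$f\in\MO$, and
\[
\Omega^1_{\widetilde\MO}\simeq
\bigl((\Omega^1_{\MO}/\MO\,df)\otimes_{\MO}\widetilde\MO\bigr)
\oplus\widetilde\MO\,dt.
\]
It follows that $df$ is part of a basis of $\Omega_{\MO}^1$. Choose
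$\eta'\in\Omega_{\MO}^{n-1}$ such that $\dlog f\wedge\eta'$ generates
$\Omega_{\MO}^n$. Then $\dlog t\wedge\eta'$ generates
$\Omega^n_{\widetilde\MO}$. By (b), we have $\omega=g'\dlog t\wedge\eta'$,
where $(g')^mh$ is a unit in $\widetilde\MO$. Lemma~\ref{l-theta} gives
\[
\sigma=\bigl((g')^mh\bigr)^p(\dlog f\wedge\eta')^{\otimes pm},
\]
and therefore $v(\sigma)=0$.
\end{proof}

\section{A family of cones}\label{s-cone}

In this section, we carry out the construction described in
Subsection~\ref{ss-sketch} and we compute the log discrepancies of the
resulting singularities.

\subsection{The variety \texorpdfstring{$V$}{V}}
Let $I:=\{\infty,0,1,\dots,p-1\}$ and $W:=k^I$. We denote the coordinates of $W$
by $x_i$ and those of $\bigwedge^2W$ by $\xi_{ij}$, so that
$\xi_{ij}(x\wedge y)=x_iy_j-x_jy_i$. Let $S:=\A^{p+1}$, with coordinates
$(a_i)_{i\in I}$, and let
\[
\Phi(x):=\sum_{i\in I}a_ix_i^p.
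\]
Note that $\Phi(y+\lambda x)=\Phi(y)+\lambda^p\Phi(x)$.

We define
\[
B:=\{(x,\xi)\in W\times\textstyle\bigwedge^2W\mid
x\neq0,\ \xi\neq0,\ x\wedge\xi=0\}.
\]
Writing $\xi=x\wedge y$, we identify $B$ with the complement of the zero section
in the vector bundle over $W\setminus\{0\}$ whose fibre over $x$ is $W/kx$.
Let $U\subset S\times B$ be the closed subscheme defined by
\begin{equation}\label{e-U}
\Phi(x)=0,\qquad\Phi(y)=1.
\end{equation}
Given the first equation, the second one does not depend on the choice of $y$.
These are linear equations in $a$, and the $2\times2$ minors of their matrix
are the $\xi_{ij}^p$. Hence $U\to B$ is an affine bundle of rank $p-1$, and $U$
is a smooth variety of dimension $3p$.

Let $\overline U$ be the closure of $U$ in $S\times W\times\bigwedge^2W$, and let
$V$ be the normalisation of $\overline U$. Finally, let
$G\subset\bigwedge^2W$ be the affine cone over the Grassmannian of planes in
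$W$. It is a normal variety of dimension $2p-1$.

\begin{lem}\label{l-V}
The variety $V$ has the following properties.
\begin{enumerate}
\item The projection $V\to S\times G$ is finite and bijective.
\item $U$ is the open subset $\{x\neq0\}$ of $V$, and its complement has
codimension at least two.
\item The morphism $(x_\infty,x_0)\colon U\to\A^2$ is smooth, with
geometrically irreducible fibres.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{e-U}, on $U$ we have
\begin{equation}\label{e-root}
\sum_{j\in I}a_j\xi_{ij}^p=x_i^p\Phi(y)-y_i^p\Phi(x)=x_i^p
\qquad(i\in I).
\end{equation}
Thus, $\overline U\to S\times G$ is finite. As both varieties have dimension
$3p$, it is surjective, and it is purely inseparable by \eqref{e-root}. Since
$S\times G$ is normal, (1) follows.

By \eqref{e-root}, a point of $\overline U$ with $x\neq0$ satisfies $\xi\neq0$.
Hence it lies in $S\times B$, and so in $U$. As $U$ is smooth, this gives the
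first part of (2). The image of $V\setminus U$ in $S\times G$ is defined by the
equations $\sum_ja_j\xi_{ij}^p=0$. Over a point $\xi\neq0$ of $G$, they form a
linear system of rank two in $a$. The locus $\{\xi=0\}$ has codimension
$2p-1\geq3$. This proves (2).

The morphism in (3) is the composition $U\to B\to W\setminus\{0\}\to\A^2$. Each
of the three maps is smooth with geometrically irreducible fibres, whence (3).
\end{proof}

\begin{nothing}[Charts]\label{n-charts}
For distinct $i,j\in I$, let $U_{ij}:=\{x_i\neq0,\ \xi_{ij}\neq0\}$. These open
subsets cover $U$. On $U_{ij}$ we choose the representative $y$ with $y_i=0$,
that is, $y_l=\xi_{il}/x_i$. The equations \eqref{e-U} determine $a_j$ and
$a_i$. Thus, the functions
\[
x_l\ \ (l\in I),\qquad y_l\ \ (l\neq i),\qquad a_l\ \ (l\neq i,j)
\]
identify $U_{ij}$ with the open subset $\{x_iy_j\neq0\}$ of $\A^{3p}$. In
particular,
\[
\omega_{ij}:=\frac{1}{x_i^{p-1}y_j^p}\,
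\bigwedge_{l=1}^{p-1}dx_l\wedge\bigwedge_{l\neq i}dy_l
\wedge\bigwedge_{l\neq i,j}da_l
\]
generates $\det\Omega^1_{U/\A^2}$ on $U_{ij}$.
\end{nothing}

\begin{lem}\label{l-glue}
The forms $\omega_{ij}$ agree up to sign, as rational sections of
$\det\Omega^1_{U/\A^2}$.
\end{lem}

\begin{proof}
Since $\xi_{ij}=x_iy_j$, we have
\[
\omega_{ij}=\Bigl(\bigwedge_{l=1}^{p-1}dx_l\Bigr)\wedge
\Bigl(x_i\bigwedge_{l\neq i}dy_l\Bigr)\wedge
\Bigl(\xi_{ij}^{-p}\bigwedge_{l\neq i,j}da_l\Bigr).
\]
The three factors are relative top forms for $W\setminus\{0\}\to\A^2$,
$B\to W\setminus\{0\}$ and $U\to B$ respectively. The first one does not involve
$i$ and $j$. Up to sign, the second one is the volume form
$(w_1,\dots,w_p)\mapsto\det(x,w_1,\dots,w_p)$ on $W/kx$. The third one is
independent of $i$ and $j$ up to sign by Cramer's rule, because
$\Omega^1_{U/B}$ is generated by the $da_l$ subject to the relations
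$\sum_lx_l^pda_l=\sum_ly_l^pda_l=0$.
\end{proof}

\begin{nothing}[The action of $\mu_p$]
We let $\mu_p$ act trivially on $S$, and linearly on $W$ with
\[
\wt(x_\infty)=0,\qquad\wt(x_l)=l\quad(0\leq l\leq p-1).
\]
This action preserves $\Phi$, and hence it induces an action on $U$. By (2) of
Lemma~\ref{l-V}, we get a $\Z/p\Z$-grading of $k[V]=\Gamma(U,\MO_U)$. In each
chart, $y_l$ is homogeneous and has the same weight as $x_l$.
\end{nothing}

\subsection{Base change to a toric variety}

\begin{nota}\label{n-T}
Fix integers $c>p$, $r\geq1$ and $m\geq1$, where $r\geq3$ if $m>1$. If $m=1$,
let $Z:=\A^r$ and $\Lambda:=\Z^r$. If $m>1$, let $Z$ be the toric variety
$\frac1m(1,-1,1,\dots,1)$, which is defined by the positive orthant and the
lattice
\[
\Lambda:=\Z^r+\Z\cdot\tfrac1m(1,-1,1,\dots,1).
\]
In both cases, $k[Z]$ is a subring of $k[z_1,\dots,z_r]$ which contains each
$z_l^m$. The variety $Z$ is normal, Cohen--Macaulay \cite{Hoc72} and smooth
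outside the origin, and $\Cl(Z)$ is finite. Let $\tau=(\tau_1,\dots,\tau_r)$ be
a basis of its character lattice and let $h:=(z_1\cdots z_r)^m$. Then
\begin{equation}\label{e-Z}
m\ddiv(\dlog\tau)+\ddiv(h)=0.
\end{equation}

Let $T:=\A^c\times Z$, where $\A^c$ has coordinates $t_1,\dots,t_c$. We give
weight one to each $t_l$ and weight zero to $k[Z]$. We fix functions
$\chi_\infty,\chi_0\in k[T]$ of weight zero, vanishing at the origin, such that
\[
\chi=(\chi_\infty,\chi_0)\colon T\to\A^2
\]
is flat. Using the morphism $(x_\infty,x_0)\colon V\to\A^2$, we define
\[
\widetilde X:=V\times_{\A^2}T,\qquad
\widetilde X^0:=U\times_{\A^2}T,\qquad
X:=\Spec k[\widetilde X]_0.
\]
Thus, $x_\infty=\chi_\infty$ and $x_0=\chi_0$ on $\widetilde X$.

Let $b_\infty:=0$ and $b_0=\dots=b_{p-1}:=1$. By (1) of Lemma~\ref{l-V} and
\eqref{e-root}, exactly one point of $\widetilde X$ lies over the origin of $T$
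and satisfies $a=b$ and $\xi=0$. We denote its image in $X$ by $P$.
\end{nota}

\begin{lem}\label{l-normal}
Both $\widetilde X$ and $X$ are normal $\Q$-factorial varieties of dimension
$3p-2+c+r$. The complement of $\widetilde X^0$ in $\widetilde X$ has
codimension at least two.
\end{lem}

\begin{proof}
Since $T$ is Cohen--Macaulay and $\chi$ is flat, the morphism
$\widetilde X\to V$ is flat with Cohen--Macaulay fibres. Hence $\widetilde X$
is $S_2$ \cite[Theorem 23.9]{Mat89}, and the last assertion follows from (2) of
Lemma~\ref{l-V}. By (3) of Lemma~\ref{l-V}, $\widetilde X^0\to T$ is smooth of
relative dimension $3p-2$, with geometrically irreducible fibres. Thus,
$\widetilde X^0$ is normal and irreducible, and so is $\widetilde X$ by Serre's
criterion. It follows that $X$ is a normal variety of the same dimension.

Next, we show that $\Cl(\widetilde X)$ is a torsion group. By
(\ref{n-charts}), the open subset $\{x_\infty\xi_{\infty0}\neq0\}$ of
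$\widetilde X$ is isomorphic to an open subset of $T\times\A^{3p-2}$, and so its
class group is finite. We only have to consider the prime divisors in its
complement. A component of $\{x_\infty=0\}$ restricts on $\widetilde X^0$ to the
pull-back of a prime divisor on $T$. Hence its class is torsion. Inside
$\{x_\infty\neq0\}$, the locus $\{\xi_{\infty0}=0\}$ is given by $y_0=0$. It is
the product of an open subset of $T$, an affine space and the irreducible
hypersurface $\sum_{l=1}^{p-1}a_ly_l^p=1$. Therefore, exactly one prime divisor
remains, and its class is torsion because it occurs in $\ddiv(\xi_{\infty0})$.

Thus, every prime divisor on $\widetilde X$ is the support of a principal
divisor $\ddiv(g)$. Since $\widetilde X\to X$ is a homeomorphism and $g^p$ is a
function on $X$, the same is true on $X$.
\end{proof}

\subsection{Log discrepancies}
On $\widetilde X$, we consider the rational top form
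\[
\omega:=\omega_{ij}\wedge dt_1\wedge\dots\wedge dt_c\wedge\dlog\tau.
\]
By Lemma~\ref{l-glue}, it does not depend on $i$ and $j$, up to sign. Given a
divisor $E$ over $X$, we write $v=\ord_E$ and
\[
v(z_l):=\frac{v(z_l^m)}m,\qquad v(z):=\sum_{l=1}^rv(z_l),\qquad
v(t):=\sum_{l=1}^cv(t_l).
\]
Note that $(v(z_1),\dots,v(z_r))\in\Lambda$.

As $\widetilde X^0\to T$ is smooth, \eqref{e-Z} and Lemma~\ref{l-normal} show
that $m\ddiv(\omega)+\ddiv(h)=0$ on $\widetilde X$, and that the locus
$\{t_1=\dots=t_c=0\}$ has codimension at least two. By
Proposition~\ref{p-formula}, we obtain
\begin{equation}\label{e-main}
a(E,X)=A(v,\omega)+v(z).
\end{equation}
In order to use Lemma~\ref{l-log}, we write
\begin{equation}\label{e-omega}
\omega=\pm g_{ij}\dlog u_{ij},
\end{equation}
where $u_{ij}$ is the sequence of homogeneous elements
\[
x_1,\dots,x_{p-1},\quad y_l\ (l\neq i),\quad a_l-b_l\ (l\neq i,j),\quad
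t_1,\dots,t_c,\quad\tau_1,\dots,\tau_r
\]
and
\[
g_{ij}:=\prod_{l=1}^{p-1}\frac{x_l}{x_i}\cdot\prod_{l\neq i}\frac{y_l}{y_j}
\cdot\prod_{l\neq i,j}(a_l-b_l)\cdot\prod_{l=1}^ct_l.
\]

\begin{lem}\label{l-bound}
Let $E$ be a divisor over $X$.
\begin{enumerate}
\item We have $a(E,X)\geq v(t)+v(z)$.
\item If the centre of $E$ is $P$, then $a(E,X)\geq p-1+v(t)+v(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $i\in I$ such that $v(x_i)$ is minimal, and then choose $j\neq i$ such
that $v(y_j)$ is minimal. The valuation $v$ is non-negative on the first two
products in $g_{ij}$. By \eqref{e-main}, \eqref{e-omega} and (1) of
Lemma~\ref{l-log},
\[
a(E,X)\geq v(g_{ij})+v(z)\geq\sum_{l\neq i,j}v(a_l-b_l)+v(t)+v(z).
\]
The sum consists of $p-1$ non-negative integers, which are all positive if the
centre of $E$ is $P$.
\end{proof}

\begin{lem}\label{l-smooth}
Let $Q$ be a point of $\widetilde X^0$ which lies over a smooth point of $Z$ and
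at which some $t_l$ does not vanish. Then $X$ is smooth at the image of $Q$.
\end{lem}

\begin{proof}
The variety $\widetilde X$ is smooth at $Q$. Over $\{t_l\neq0\}$, the morphism
$\widetilde X\to X$ is flat, as $1,t_l,\dots,t_l^{p-1}$ is a basis of the
structure sheaf. Regularity descends along flat local homomorphisms.
\end{proof}

\begin{prop}\label{p-terminal}
Assume that $\chi_\infty$ and $\chi_0$ are monomials in
$t_1,\dots,t_c,z_1,\dots,z_r$ without a common variable. Then $X$ is terminal.
\end{prop}

\begin{proof}
Let $E$ be an exceptional divisor over $X$. We use (1) of Lemma~\ref{l-bound}
repeatedly. If all the $v(t_l)$ are positive, then $a(E,X)\geq c/p>1$. If $m>1$
and all the $v(z_l)$ are positive, then
\[
a(E,X)\geq v(z_1z_2)+v(z_3)>1,
\]
because $z_1z_2\in k[Z]$. Hence we may assume that some $v(t_l)$ is zero and,
if $m>1$, that some $v(z_l)$ is zero. Then all the $v(t_l)$ and $v(z_l)$ are
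integers.

Let $Q\in\widetilde X$ be the point over the generic point of the centre of
$E$. If $Q\in\widetilde X^0$, then Lemma~\ref{l-smooth} implies that
$a(E,X)\geq2$. Otherwise, $v(\chi_\infty)$ and $v(\chi_0)$ are both positive. By
assumption, $v$ is then positive on at least two of the variables, and again
$a(E,X)\geq2$.
\end{proof}

\subsection{Twisted divisors}

\begin{dfn}
A divisor $E$ over $X$ is \emph{twisted} if $v(t_1)\notin\Z$.
\end{dfn}

\begin{prop}\label{p-lower}
Let $E$ be a divisor over $X$ with centre $P$.
\begin{enumerate}
\item If $E$ is not twisted, then $a(E,X)\geq p-1+c+v(z)$.
\item If $E$ is twisted, then $v(\chi_0)>v(\chi_\infty)$.
\item If $E$ is twisted, then $a(E,X)\geq2p-1+\frac cp+v(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $E$ is not twisted, then each $v(t_l)$ is a positive integer. Thus, (1) is a
consequence of (2) of Lemma~\ref{l-bound}.

From now on, we assume that $v(t_1)=e/p$, where $e$ is prime to $p$. For any
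non-zero homogeneous element $u$, we have
\begin{equation}\label{e-residue}
v(u)\equiv\frac{e\wt(u)}p\mod\Z.
\end{equation}
Since $E$ has centre $P$, we also have $v(a_\infty)>0$ and
$v(a_0)=\dots=v(a_{p-1})=0$.

We show (2). By \eqref{e-residue}, the integers $v(a_lx_l^p)$ for
$0\leq l\leq p-1$ are pairwise distinct modulo $p$. Hence the equation
$\Phi(x)=0$ yields
\[
v(a_\infty)+p\,v(x_\infty)
=v\Bigl(\sum_{l=0}^{p-1}a_lx_l^p\Bigr)=\min_{0\leq l\leq p-1}p\,v(x_l).
\]
It follows that $v(x_l)>v(x_\infty)$ for $0\leq l\leq p-1$. The case $l=0$ is
(2).

We show (3). We use the chart with $(i,j)=(\infty,0)$, in which
\[
\sum_{l=0}^{p-1}a_ly_l^p=1.
\]
Once more, the terms have pairwise distinct values, so that the smallest value
is zero. By \eqref{e-residue}, this means that $v(y_0)=0$ and $v(y_l)>0$ for
$1\leq l\leq p-1$. In particular, $v(a_0y_0^p-1)>0$. As $v(a_0-1)>0$ and
$y_0-1$ has weight zero, we get $v(y_0-1)\geq1$.

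Let $u$ be the sequence
\begin{equation}\label{e-u}
\frac{x_l}{x_\infty},\ \ y_l,\ \ a_l-1\quad(1\leq l\leq p-1),\qquad
y_0-1,\qquad t_1,\dots,t_c,\qquad\tau_1,\dots,\tau_r.
\end{equation}
Since $x_\infty$ is a function on $T$, the product of $dx_\infty$ with a top
form on $T$ is zero. Hence \eqref{e-omega} can be rewritten as
$\omega=\pm g\dlog u$, where
\begin{equation}\label{e-g}
g:=\frac{y_0-1}{y_0^p}\cdot
\prod_{l=1}^{p-1}\Bigl(\frac{x_l}{x_\infty}\cdot y_l\cdot(a_l-1)\Bigr)
\cdot\prod_{l=1}^ct_l.
\end{equation}
The numbers $v(x_l/x_\infty)$ for $1\leq l\leq p-1$ are positive and, by
\eqref{e-residue}, they represent all the non-zero classes in
$\frac1p\Z/\Z$. Thus, their sum is at least $\frac{p-1}2$. The same applies to
the numbers $v(y_l)$. Therefore,
\[
v(g)\geq1+\frac{p-1}2+\frac{p-1}2+(p-1)+\frac cp=2p-1+\frac cp.
\]
Now (3) follows from \eqref{e-main} and (1) of Lemma~\ref{l-log}.
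\end{proof}

The bound in (3) of Proposition~\ref{p-lower} is attained whenever the
inequality in (2) permits it:

\begin{prop}\label{p-upper}
Let $\zeta=(\zeta_1,\dots,\zeta_r)\in\Lambda$ have positive entries, and let
$\nu$ be the monomial valuation on $T$ with $\nu(t_l)=1/p$ and
$\nu(z_l)=\zeta_l$. If $\nu(\chi_0)>\nu(\chi_\infty)$, then there exists a
divisor $E$ over $X$ with centre $P$ such that $v(z_l)=\zeta_l$ for all $l$ and
\[
a(E,X)=2p-1+\frac cp+\sum_{l=1}^r\zeta_l.
\]
\end{prop}

\begin{proof}
By (\ref{n-charts}), the elements \eqref{e-u} are algebraically independent and
they generate the function field of $\widetilde X$. Let $v$ be the monomial
valuation in these elements which extends $\nu$ and satisfies
\[
v(x_l/x_\infty)=v(y_l)=\frac lp,\qquad v(a_l-1)=v(y_0-1)=1
\qquad(1\leq l\leq p-1).
\]
The numbers $\nu(\tau_l)$ are integers, as $\zeta\in\Lambda$. By (2) of
Lemma~\ref{l-log}, $v$ restricts to a divisorial valuation of the function field
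of $X$, and
\[
A(v,\omega)=v(g)=2p-1+\frac cp,
\]
where $g$ is given by \eqref{e-g}.

By \eqref{e-main}, it remains to check that $v$ has centre $P$. We have
$v(x_\infty)=\nu(\chi_\infty)>0$, and $v(x_l)>v(x_\infty)$ for
$0\leq l\leq p-1$. Since all the $v(y_l)$ are non-negative, $v$ is positive on
the coordinates of $\xi=x\wedge y$. The equalities
\[
a_0=y_0^{-p}\Bigl(1-\sum_{l=1}^{p-1}a_ly_l^p\Bigr),\qquad
a_\infty=-\sum_{l=0}^{p-1}a_l\Bigl(\frac{x_l}{x_\infty}\Bigr)^p
\]
show that $v(a_0-1)>0$ and $v(a_\infty)>0$. Thus, the centre of $v$ on
$S\times G\times T$ is the point $(b,0,0)$. As $\widetilde X$ is finite over
$S\times G\times T$, the valuation $v$ has a centre on $\widetilde X$, and it is
the unique point over $(b,0,0)$.
\end{proof}

\subsection{Summary of notation}
The varieties of this section fit in the diagram
\[
\begin{CD}
X @<<< \widetilde X @>>> V\\
@. @VVV @VV{(x_\infty,x_0)}V\\
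@. T=\A^c\times Z @>{(\chi_\infty,\chi_0)}>> \A^2,
\end{CD}
\]
where the square is cartesian and $X=\widetilde X/\mu_p$. The singularity
$P\in X$ has dimension $3p-2+c+r$. It is determined by the integers $c,r,m$ and
the functions $\chi_\infty,\chi_0$ of Notation~\ref{n-T}.

\section{Examples}\label{s-examples}

We now choose the data in Notation~\ref{n-T}. One choice gives
Theorem~\ref{intro-index} (Subsection~\ref{ss-index}) and another one gives
Theorem~\ref{intro-pia} (Subsection~\ref{ss-pia}).

\subsection{Terminal singularities of large index}\label{ss-index}

\begin{nota}\label{n-index}
Let $n$, $\alpha$ and $d$ be as in Theorem~\ref{intro-index}. We define
\[
c:=\lceil\alpha\rceil-p,\qquad r:=n-3p+2-c,\qquad
s:=\alpha-2p-\frac cp.
\]
The bounds on $\alpha$ imply that $c\geq p+3$ and $r\geq4$. Moreover, $s>0$.
Indeed, as $c<\alpha-p+1$ and $\alpha\geq2p+3$, we have
\[
ps>(p-1)\alpha-2p^2+p-1\geq2p-4\geq0.
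\]
Let $e:=\lceil s\rceil-1\geq0$ and write
\[
s=e+(r-2)\lambda,\qquad\text{so that}\qquad
0<\lambda\leq\frac1{r-2}\leq\frac12.
\]
We fix a positive multiple $m$ of $(r-2)d$ such that $m\lambda$ is an integer
and $m\lambda\geq2$. Then $m\geq4$, and $N:=ms-1$ is a positive integer. Let
\[
\chi_\infty:=t_1^{pN},\qquad\chi_0:=(z_3\cdots z_r)^m.
\]
The morphism $\chi$ is the product of two dominant morphisms $\A^c\to\A^1$ and
$Z\to\A^1$, and hence it is flat. Let $P\in X$ be the resulting singularity.
\end{nota}

\begin{thm}\label{t-index}
In the setting of Notation~\ref{n-index},
\begin{enumerate}
\item $a(E,X)\geq\alpha$ for every divisor $E$ over $X$ with centre $P$, and
\item there exist divisors $E_0$ and $E_1$ over $X$ with centre $P$ such that
\[
a(E_0,X)=\alpha,\qquad a(E_1,X)=\alpha+\frac{r-2}m.
\]
\end{enumerate}
\end{thm}

\begin{proof}
We first show (1). The function $z_1z_2\in k[Z]$ vanishes at $P$, so that
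\[
v(z)=v(z_1z_2)+\frac{v(\chi_0)}m\geq1+\frac{v(\chi_0)}m.
\]
If $E$ is not twisted, then (1) of Proposition~\ref{p-lower} gives
$a(E,X)\geq p+c=\lceil\alpha\rceil$. If $E$ is twisted, then (2) of
Proposition~\ref{p-lower} gives
\[
v(\chi_0)>v(\chi_\infty)=pN\,v(t_1)\geq N.
\]
As $v(\chi_0)$ is an integer, we get $v(\chi_0)\geq N+1=ms$ and
$v(z)\geq1+s$. By (3) of Proposition~\ref{p-lower},
\[
a(E,X)\geq2p+\frac cp+s=\alpha.
\]

We turn to (2). For $i\in\{0,1\}$, let $\lambda_i:=\lambda+i/m$ and
\[
\zeta^{(i)}:=(\lambda_i,\ 1-\lambda_i,\ \lambda_i+e,\
\lambda_i,\ \dots,\ \lambda_i).
\]
Since $m\lambda_i\in\Z$ and $0<\lambda_i<1$, this is a vector in $\Lambda$ with
positive entries. The associated monomial valuation $\nu$ satisfies
\[
\nu(\chi_0)=ms+(r-2)i>N=\nu(\chi_\infty),
\]
and the sum of the entries of $\zeta^{(i)}$ is $1+s+(r-2)i/m$. Thus,
Proposition~\ref{p-upper} provides the divisor $E_i$.
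\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-index}]
Let $P\in X$ be as in Notation~\ref{n-index}. By Lemma~\ref{l-normal} and
Proposition~\ref{p-terminal}, $X$ is a $\Q$-factorial terminal variety of
dimension $3p-2+c+r=n$. By Theorem~\ref{t-index}, we have $\mld_P(X)=\alpha$.
If $qK_X$ is Cartier at $P$, then $q\cdot a(E_0,X)$ and $q\cdot a(E_1,X)$ are
integers. Hence $q$ is divisible by $m/(r-2)$, which is a multiple of $d$.
\end{proof}

\subsection{Failure of precise inversion of adjunction}\label{ss-pia}

\begin{nota}\label{n-pia}
Fix $n\geq4p+5$ and let $c:=n-3p$. We apply the construction of
Notation~\ref{n-T} twice, with this value of $c$ and with $m=1$. We denote by
$Y$ the variety obtained from
\[
r=2,\qquad\chi_\infty=z_2+t_1^{pc},\qquad\chi_0=z_1,
\]
and by $D$ the variety obtained from
\[
r=1,\qquad\chi_\infty=t_1^{pc},\qquad\chi_0=z_1.
\]
In both cases, $\chi$ is flat. Since $z_2$ has weight zero, we have
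$k[D]=k[Y]/(z_2)$. Thus, $D$ is the Cartier divisor $\ddiv(z_2)$ on $Y$, and
the distinguished points $P$ of $Y$ and $D$ coincide.
\end{nota}

\begin{lem}\label{l-plt}
The varieties $Y$ and $D$ are normal, $\Q$-factorial and terminal, and
$\dim Y=n$. The pair $(Y,D)$ is plt.
\end{lem}

\begin{proof}
For $D$, we apply Lemma~\ref{l-normal} and Proposition~\ref{p-terminal}. These
results apply to $Y$ as well, because we may use $z_2+t_1^{pc}$ in place of
$z_2$ as a coordinate of weight zero on $T=\A^{c+2}$.

We return to the original coordinates. Let $E$ be an exceptional divisor over
$Y$. By (1) of Lemma~\ref{l-bound},
\[
a(E,Y,D)=a(E,Y)-v(z_2)\geq v(t)+v(z_1).
\]
If the right hand side is zero, then the centre of $E$ meets the open subset
$\{t_1^pz_1\neq0\}$. As $z_1=x_0$, Lemma~\ref{l-smooth} shows that both $Y$ and
$D$ are smooth there. Hence $a(E,Y,D)>0$ in every case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-pia}]
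We use Notation~\ref{n-pia}. By Lemma~\ref{l-plt}, only (3) has to be shown.

We apply Proposition~\ref{p-upper} to $Y$ with $\zeta=(2,1)$. This is possible,
since $\nu(\chi_0)=2$ and $\nu(\chi_\infty)=1$. We obtain a divisor $E$ with
centre $P$ such that
\[
a(E,Y,D)=\Bigl(2p-1+\frac cp+3\Bigr)-1=\frac np+2p-2.
\]

Now let $F$ be a divisor over $D$ with centre $P$, and let $v=\ord_F$. Note that
$v(z_1)\geq1$. If $F$ is not twisted, then $a(F,D)\geq p+c$ by (1) of
Proposition~\ref{p-lower}. If $F$ is twisted, then $v(z_1)>pc\,v(t_1)\geq c$ by
(2) of Proposition~\ref{p-lower}, and so $a(F,D)>2p-1+c\geq p+c$ by (3) of
Proposition~\ref{p-lower}. Therefore,
\[
\mld_P(D)\geq p+c=n-2p.
\]

Finally, the inequality $\frac np+2p-2<n-2p$ is equivalent to
$(p-1)n>4p^2-2p$. It holds because $(p-1)(4p+5)=4p^2-2p+(3p-5)$.
\end{proof}

\end{document}
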